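# The Constraint Loop Problem is coNP-Complete over the Rationals and the Reals

Claude

*Autonomous unpublished manuscript*

**Abstract.** A linear constraint loop relates the current and next values of its variables by a conjunction of linear inequalities. It terminates if no initial state admits an infinite execution. For non-strict inequalities, termination over the reals was shown decidable in dimension 2 by Guilmant, Lefaucheux, Ouaknine and Worrell, and recently in every dimension by Karimov, Ouaknine and Worrell. We show that termination is decidable over the rationals, in every dimension and with strict inequalities allowed. More precisely, over both the rationals and the reals the problem is coNP-complete, and it is solvable in polynomial time in each fixed dimension. Over the integers we prove undecidability when a linear precondition is given. Without a precondition we prove it assuming a known conjecture on the iterates of $x\mapsto\lceil 3x/2\rceil$.

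## 1 Introduction

Linear constraint loops are among the simplest non-deterministic programs studied in termination analysis. Such a loop has a vector $u$ of $d$ variables and takes the form
$$\mathsf{while}\ (\mathsf{true})\ \mathsf{do}\quad Au+Bu'\ge c\ \wedge\ A'u+B'u'>c'.$$
Here $u'$ holds the values after an iteration and all coefficients are rational. A guard is simply a constraint that does not mention $u'$. A *run* over $\mathbb D\in\{\mathbb Z,\mathbb Q,\mathbb R\}$ is an infinite sequence in $\mathbb D^d$ whose consecutive entries satisfy the constraints. The *Termination Problem* over $\mathbb D$ asks whether a given loop has no run over $\mathbb D$.

For deterministic affine updates, decidability is due to Tiwari over $\mathbb R$ [23], to Braverman over $\mathbb Q$ [7], and to Hosseini, Ouaknine and Worrell over $\mathbb Z$ [15]. The non-deterministic case goes back to a question in [7]; see the survey [5]. Guilmant, Lefaucheux, Ouaknine and Worrell [14] decided it over $\mathbb R$ for two variables, using witnesses related to the geometric non-termination arguments of [17]. Goliasova and Karimov [13] made that procedure polynomial-time.

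The closest work to ours is that of Karimov, Ouaknine and Worrell [16], who settle the real case in every dimension. They show that a non-terminating loop has an exponential-polynomial run, and they reduce non-termination to the existential theory of the reals. This gives polynomial space in general and polynomial time in fixed dimension. The results of [13, 14, 16] concern non-strict inequalities over $\mathbb R$, and [16] explicitly leaves out $\mathbb Q$ and $\mathbb Z$. Our main result is the following.

**Theorem 1.** *Over $\mathbb Q$ and over $\mathbb R$, the Termination Problem is coNP-complete. It is coNP-hard even if all inequalities are non-strict. In each fixed dimension it is decidable in polynomial time.*

The upper bounds come from witnesses of non-termination. To define them, add a variable $t$ with $t'=t$ and $t>0$, and multiply all constant terms by $t$. This preserves termination over $\mathbb Q$ and over $\mathbb R$. So we may assume that the loop is *homogeneous*: it is given by integer linear forms
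$$\ell_i(u,u')=a_iu+b_iu'\qquad(1\le i\le m)$$
on $\mathbb R^d\times\mathbb R^d$, which must be non-negative, and positive for $i$ in a given set $S$.

The $i$-th *slack* of a sequence $x$ is the sequence $(\ell_ix)(n)=\ell_i(x_n,x_{n+1})$. A *term* with *base* $\mu\in\mathbb C\setminus\{0\}$ is a sequence $p(n)\mu^n$ with $p\in\mathbb C[n]^d$. As in [16], a sequence is *regular* if it is a finite sum of real terms with distinct positive bases. A sequence $y$ is *dominated* by $x$ if $\ell_iy=O(\ell_ix)$ for all $i$. For $Z\subseteq\{1,\dots,m\}$, let $N_Z\subseteq\mathbb R^d$ be the space of first entries of finitely supported sequences whose slacks indexed by $Z$ all vanish.

**Definition 2.** A *real witness* is a regular sequence $x_n=\sum_jp_j(n)\lambda_j^n$ such that

- **(W1)** every slack of $x$ is identically zero or eventually positive, and is eventually positive if $i\in S$.

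Let $Z=\{i:\ell_ix=0\}$. The witness is *rational* if moreover

- **(W2)** each $\lambda_j$ is algebraic and $p_j$ has coefficients in $\mathbb Q(\lambda_j)^d$;
- **(W3)** for each $j$ and each embedding $\tau:\mathbb Q(\lambda_j)\to\mathbb C$, there is a term $q(n)\tau(\lambda_j)^n$ dominated by $x$ such that $q-\tau(p_j)$ has coefficients in the complex span of $N_Z$.

A witness has *degree at most $k$* if the $p_j$ do and, in the rational case, the polynomials $q$ can be chosen to do so too.

**Theorem 3.** *A homogeneous loop has a run over $\mathbb R$ if and only if it has a real witness. It has a run over $\mathbb Q$ if and only if it has a rational witness.*

A rational witness need not take rational values. The next example shows that one cannot simply look for rational runs in closed form.

**Example 4.** Let $f(z)=z^2-3z+1$, with smaller root $\lambda=(3-\sqrt5)/2$, and let $\sigma$ be the shift on sequences. Consider the loop with state $(w_n,\dots,w_{n+3})$ that requires $0<w_{n+1}\le w_n$ and $f(\sigma)^2w\le0$. The sequence $w_n=\lambda^n-4^{-n}$ gives a rational witness, because $N_Z=\mathbb R^4$ and we may take $q=0$. So the loop has a rational run.

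However, no rational run is a linear recurrence sequence. Its generating function would lie in $\mathbb Q(z)$ and tend to $+\infty$ at its radius of convergence $r\ge1$. The last constraint then forces $f(r)=0$. So the conjugate $\lambda<1$ of $r$ would also be a pole, which is absurd.

Over the integers, Ben-Amram, Genaim and Masud [4] proved undecidability when an irrational coefficient is allowed, and EXPSPACE-hardness when a precondition is given. Carelli [8] showed that dimension one is decidable assuming the Uniform Distribution Conjecture of Matthews and Watts [20]. That conjecture implies the following statement, as does the normality conjecture of [2].

> **(D)** For all integers $x,k\ge1$, the orbit of $x$ under $x\mapsto\lceil3x/2\rceil$ meets every residue class modulo $2^k$.

**Theorem 5.** *(i) It is undecidable whether a given loop has a run over $\mathbb Z$ that starts in a given rational polyhedron. (ii) If (D) holds, the Termination Problem over $\mathbb Z$ is undecidable.*

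We have not been able to remove (D), so the unconditional status of the Termination Problem over $\mathbb Z$ remains open. We also do not treat the non-polyhedral relations that [14] allows in dimension 2.

For loops with non-strict inequalities, the real half of Theorem 3 is due to [16]. Our proof uses generating functions in place of their induction on the dimension. It is related in spirit to the local-global principles for positive polynomial vectors in [10, 11]. Finding rational points in a non-terminating set through its linear span is an idea of Braverman [7]. The sources of the hardness constructions are given where they are used.

## 2 Preliminaries

### 2.1 Key notations

A subspace $U\subseteq\mathbb R^d$ is *rational* if it is spanned by rational vectors. We write $U_{\mathbb C}$ for its complex span. A *tail* of a sequence $x$ is a sequence $(x_{n+n_0})_n$.

The $i$-th slack of the term $p(n)\mu^n$ is $(\partial_i^\mu p)(n)\,\mu^n$, where
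$$(\partial_i^\mu p)(n)=a_ip(n)+\mu\,b_ip(n+1).$$
Hence each non-zero slack of a real witness $x$ is asymptotic to a positive multiple of some $n^{k_i}\rho_i^n$. For $i\in Z$ put $\rho_i=k_i=0$. The pairs $(\rho_i,k_i)$ form the *profile* of $x$. A term $q(n)\mu^n$ is dominated by $x$ exactly when, for all $i$,
$$\partial_i^\mu q=0\ \text{ if }\rho_i<|\mu|,\qquad \deg\partial_i^\mu q\le k_i\ \text{ if }\rho_i=|\mu|.\tag{1}$$
If $\lambda>0$ is one of the $\rho_i$, the term $p(n)\lambda^n$ of $x$ satisfies, for all $i$,
$$\begin{aligned}&\partial_i^\lambda p=0&&\text{if }\rho_i<\lambda,\\&\partial_i^\lambda p\text{ has degree }k_i\text{ and positive leading coefficient}&&\text{if }\rho_i=\lambda.\end{aligned}\tag{2}$$
Conversely, take any pairs $(\rho_i,k_i)$ with $\rho_i>0$ for $i\in S$, and a real solution of (2) for each positive value $\lambda$ among the $\rho_i$. The sum of the corresponding terms is a real witness with that profile.

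The states that can reach $0$ in $k$ steps, while keeping the slacks in $Z$ zero, form an increasing chain of subspaces that stabilises by $k=d$. So $N_Z$ is rational and computable in polynomial time.

### 2.2 Linear Inequalities and Algebraic Numbers

The first two facts below hold over every ordered field [22]. For the third see [3].

- **(F1)** (Motzkin) The system $g_iv>0$ $(i\in I)$, $g_iv=0$ $(i\in L)$ is infeasible if and only if there is a dependence $\sum_{i\in I\cup L}h_ig_i=0$ whose coefficients on $I$ are non-negative and not all zero. The dependence can be taken to have minimal support.
- **(F2)** A feasible system of non-strict linear inequalities has a *basic* solution. This is obtained by choosing a non-singular square submatrix, making its rows tight, and setting the unknowns outside it to zero. A feasible bounded linear program has a basic optimal solution. In homogeneous systems we replace $>0$ by $\ge1$ before applying this.
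- **(F3)** Represent an algebraic number by its minimal polynomial and an isolating approximation. The moduli of roots of non-zero integer polynomials of size at most $s$ (written densely) are at most $2^{s^{O(1)}}$, and distinct ones differ by at least $2^{-s^{O(1)}}$. Computing conjugates, comparing moduli, and finding the sign of an integer polynomial at a real algebraic number all take polynomial time.

### 2.3 Power Series with Non-Negative Coefficients

We need a variant of Pringsheim's theorem.

**Lemma 6.** *Let $r\ge0$. Let $F_1,\dots,F_s$ be power series with non-negative coefficients that converge at $r$. Let $h_1,\dots,h_s$ be real polynomials that are positive on some interval $(r,r+\varepsilon)$. If $F=\sum_ih_iF_i$ has radius of convergence greater than $r$, then so does every $F_i$.*

*Proof.* Put $t=z-r$ and write $h_i=t^{e_i}u_i(t)$ with $u_i(0)>0$. If $F_i=\sum_nf_{in}z^n$, let
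$$c_{ik}=\sum_{n\ge k}\binom nk f_{in}r^{n-k}\in[0,\infty].$$
We claim that all $c_{ik}$ are finite and that, as formal series in $t$,
$$\sum_it^{e_i}u_i(t)\sum_kc_{ik}t^k=F(r+t).\tag{3}$$
This is clear if $r=0$, so let $r>0$. If $c_{ij}<\infty$ for all $j<k$, then for $0\le z<r$,
$$F_i(z)=\sum_{j<k}c_{ij}t^j+t^kR_{ik}(z).\tag{4}$$
Here $R_{ik}$ is non-negative and increases to $c_{ik}$ as $z\uparrow r$. Indeed, the corresponding remainder for $z^n$ is the complete homogeneous symmetric polynomial of degree $n-k$ in $z$ and $k$ copies of $r$. Also $tR_{ik}\to0$, since $R_{i0}$ is bounded and $tR_{ik}=R_{i,k-1}-c_{i,k-1}$ for $k\ge1$.

Suppose some $c_{ik}$ is infinite. Let $\kappa=\min\{e_i+k:c_{ik}=\infty\}$ and $k_i=\max(\kappa-e_i,0)$. By (4), the function
$$\Phi(z)=\sum_it^{e_i+k_i-\kappa}u_i(t)R_{ik_i}(z)$$
equals $t^{-\kappa}$ times the difference of $F$ and a polynomial. So it is meromorphic at $r$. As $z\uparrow r$, the summands with $e_i>\kappa$ tend to $0$. The others are eventually non-negative, and one of them tends to $+\infty$. Thus $\Phi\to+\infty$ while $t\Phi\to0$, which is impossible for a meromorphic function. So all $c_{ik}$ are finite, and (3) follows from (4).

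For large $K$, every series $u_i(t)/(1-Kt)$ has non-negative coefficients. Dividing (3) by $1-Kt$ shows that $u_i(0)c_{ik}$ is at most the coefficient of $t^{k+e_i}$ in $F(r+t)/(1-Kt)$. That series has a positive radius of convergence. Hence $F_i(r+t)=\sum_kc_{ik}t^k<\infty$ for some $t>0$. ∎

## 3 Deciding the Constraint Loop Problem

Section 3.1 builds runs from witnesses. Section 3.2 extracts a real witness from a run. Section 3.3 shows that a rational run yields a witness with enough dominated terms to satisfy (W3). Section 3.4 moves the bases to small algebraic numbers, which completes Theorem 3. Sections 3.5 and 3.6 prove Theorem 1.

### 3.1 A Sufficient Condition for the Existence of a Run

**Proposition 7.** *A loop with a real witness has a run over $\mathbb R$. A loop with a rational witness has a run over $\mathbb Q$.*

*Proof.* Some tail of a real witness is a run. Now let $x$ be a rational witness.

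Write $p_j=\sum_k\lambda_j^kp_{jk}$, where $0\le k<[\mathbb Q(\lambda_j):\mathbb Q]$ and $p_{jk}\in\mathbb Q[n]^d$. Let $U$ be the rational subspace spanned by $N_Z$ and the coefficients of all $p_{jk}$. By the Vandermonde determinant, $U_{\mathbb C}$ is spanned by $N_Z$ and the values of the polynomials $\tau(p_j)$.

Let $\mathcal G$ be the real vector space of sequences in $U$ that are dominated by $x$ and whose slacks in $Z$ vanish identically. For $i\notin Z$ the ratio $(\ell_ix)(n+1)/(\ell_ix)(n)$ has a finite positive limit. So $\mathcal G$ is closed under taking tails. It is also closed under prepending a vector of $U$, provided the slacks in $Z$ remain zero.

Every vector of $U$ is the first entry of some element of $\mathcal G$. For vectors of $N_Z$, use finitely supported sequences. Modulo $N_Z$, the space $U$ is spanned by the first entries of the real and imaginary parts of tails of the terms in (W3), and these sequences lie in $\mathcal G$.

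Let $\Omega$ consist of those $y\in\mathcal G$ such that, for all $i\notin Z$, the slack $\ell_iy$ is everywhere positive and $\ell_ix=O(\ell_iy)$. The elements of $\Omega$ are runs. The set $\Omega$ contains a tail of $x$ and is closed under taking tails. If $y\in\Omega$ and $w^1,\dots,w^s\in\mathcal G$, then $y+\sum_k\varepsilon_kw^k\in\Omega$ for all sufficiently small real $\varepsilon_k$. In particular, some $y\in\Omega$ has $y_0$ rational.

Given such a $y$, the set
$$\{u\in U:\ell_i(y_0,u)=0\text{ for all }i\in Z\}$$
is an affine space that is defined over $\mathbb Q$ and contains $y_1$. For every direction $w$ of this space, $\mathcal G$ contains a sequence beginning with $0,w$. So we can perturb $y$ within $\Omega$, keeping $y_0$ and making $y_1$ rational. Output $y_0$, replace $y$ by $(y_{n+1})_n$, and repeat. The outputs form a run over $\mathbb Q$. ∎

### 3.2 Necessary Condition for the Existence of a Real Run

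In this subsection the forms $\ell_i$ may have arbitrary real coefficients.

**Proposition 8.** *Let $y$ be a sequence in $\mathbb R^d$ whose slacks are all non-negative. There is a regular sequence $x$ of degree at most $d$ such that $\ell_ix=0$ if $\ell_iy$ is eventually zero, and $\ell_ix$ is eventually positive otherwise.*

*Proof.* Passing to a tail, assume that the eventually zero slacks of $y$ are identically zero, and let $Z$ index them. Put
$$g_i(z)=za_i+b_i,\qquad F_i(z)=\sum_n(\ell_iy)(n)z^n.$$
Every sequence $x$ satisfies the formal identity
$$g_i(z)\sum_nx_nz^n=z\sum_n(\ell_ix)(n)z^n+b_ix_0.\tag{5}$$
Consequently, for polynomials $h_i$,
$$\sum_ih_ig_i=0\quad\Longrightarrow\quad\sum_ih_i\,(zF_i+b_iy_0)=0.\tag{6}$$

Group the indices $i\notin Z$ into classes according to the interval $C_i=\{z\ge0:F_i(z)<\infty\}$. Fix a class $I$ with interval $C$, and let $L=Z\cup\{i:C_i\supsetneq C\}$. We claim that some real term of degree at most $d$ has zero slacks on $L$ and eventually positive slacks on $I$. Moreover, the reciprocal of its base can be taken to be:

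1. $r$, if $C=[0,r)$ with $r<\infty$;
2. any number slightly larger than $r$, if $C=[0,r]$;
3. any sufficiently large number, if $C=[0,\infty)$.

Given the claim, choose one term per class so that larger intervals have strictly smaller bases, and let $x$ be their sum. For $i\in I$, the terms with larger bases contribute zero to $\ell_ix$. The term of $I$ contributes positively and outgrows the remaining ones. All terms contribute zero on $Z$. So it remains to prove the claim.

**Case 1: $C=[0,r)$ with $r<\infty$.** Take a basis of polynomial vectors for the dependences over $\mathbb R(z)$ among the $g_i$ with $i\in I\cup L$. For all but finitely many real $z$, it specialises to a basis of the dependences among the vectors $g_i(z)$. By (6), for all but finitely many $z\in(0,r)$, the system
$$g_i(z)v=zF_i(z)+b_iy_0\qquad(i\in I\cup L)$$
therefore has a solution $v\in\mathbb R^d$. As $z\uparrow r$, the right-hand sides tend to $+\infty$ on $I$. On $L$ they are bounded in absolute value by some $\beta$. Hence the optimum of the linear program
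$$\max t\quad\text{subject to}\quad t\le\frac1{r-z},\quad g_i(z)v\ge t\ \ (i\in I),\quad|g_i(z)v|\le\beta\ \ (i\in L)$$
tends to $+\infty$.

By (F2), a single choice of submatrix gives an optimal solution along some sequence $z_k\uparrow r$. Its determinant has degree at most $d$ in $z$. Cramer's rule thus gives $v\in\mathbb R(z)^d$, with a pole of order at most $d+1$ at $r$, such that $g_iv$ is bounded along $(z_k)$ for $i\in L$ and tends to $+\infty$ along $(z_k)$ for $i\in I$.

The principal part of $v$ at $r$ is the generating function of a term $x_n=p(n)r^{-n}$ with $\deg p\le d$. By (5), $z\sum_n(\ell_ix)(n)z^n$ differs from $g_iv$ by a function holomorphic at $r$. The generating function of a non-zero scalar term with base $1/r$ tends to $\pm\infty$ as $z\uparrow r$, according to the sign of the leading coefficient. So $\ell_ix$ is zero on $L$ and eventually positive on $I$.

**Cases 2 and 3: $C=[0,r]$ or $C=[0,\infty)$.** Order $\mathbb R(z)$ by the sign just to the right of $r$ in Case 2, and by the sign for large $z$ in Case 3. Suppose that some $v\in\mathbb R(z)^d$ has $g_iv>0$ on $I$ and $g_iv=0$ on $L$. For real $z$, the term $v(z)z^{-n}$ has slacks $g_i(z)v(z)z^{-n-1}$, and the claim follows.

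Otherwise (F1) gives a dependence $\sum_{i\in I\cup L}h_ig_i=0$ with $h_i\ge0$ on $I$ and with $I'=\{i\in I:h_i\ne0\}$ non-empty. After multiplying by a square, the $h_i$ are polynomials. By (6),
$$\sum_{i\in I'}zh_iF_i=-\sum_{i\in L}zh_iF_i-\sum_{i\in I\cup L}h_ib_iy_0.$$
In Case 2 the right side has radius of convergence greater than $r$. By Lemma 6 so does $F_i$ for $i\in I'$, contradicting $C_i=[0,r]$.

In Case 3 we have $L=Z$, so the right side is a polynomial. But each $F_i$ with $i\in I'$ has infinitely many positive coefficients. The left side therefore outgrows every polynomial as $z\to+\infty$, again a contradiction. ∎

If $y$ is a run, the resulting $x$ is a real witness.

### 3.3 Necessary Condition for the Existence of a Rational Run

Given a subspace $U$ and an index set $Z$, call a complex sequence *admissible* if its entries lie in $U_{\mathbb C}$ and its slacks in $Z$ vanish.

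**Proposition 9.** *Suppose that the loop has a run over $\mathbb Q$. Then there are a rational subspace $U$ and a real witness $x$ of degree at most $3d$, with entries in $U$ and with $Z=\{i:\ell_ix=0\}$, that have the following property. For every admissible term $p(n)\mu^n$ there is a term $q(n)\mu^n$ of degree at most $3d$, dominated by $x$, such that $q-p$ has coefficients in $(N_Z)_{\mathbb C}$.*

*Proof.* Let $y$ be a rational run. Passing to a tail, assume that all tails of $y$ span the same space $U$, and that every eventually zero slack of $y$ is identically zero. Let $Z$ index these slacks. The space $U$ is rational.

**A deterministic quotient.** Let
$$W=\{(u,u')\in U^2:\ell_i(u,u')=0\text{ for all }i\in Z\}.$$
As $y$ spans $U$, the first projection of $W$ is all of $U$. So $W$ contains the graph of a linear map $M:U\to U$. Put
$$W_0=\{w:(0,w)\in W\},\qquad R=W_0+MW_0+\dots+M^{d-1}W_0.$$
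Then $MR\subseteq R$, and $(u,u')\in W$ exactly when $u\in U$ and $u'-Mu\in W_0$. The states reachable from $u$ in $d$ steps of $W$ form the set $M^du+R$. This contains $0$ when $u\in R$, so $R\subseteq N_Z$. In the quotient $Q=U_{\mathbb C}/R_{\mathbb C}$, every admissible sequence becomes an orbit of $M$.

**A maximal witness.** Let $\mathcal X$ be the set of admissible regular sequences of degree at most $3d$ whose slacks outside $Z$ are eventually positive. Its elements are real witnesses. It is closed under addition, and it is non-empty by Proposition 8 applied in $U$.

For $x\in\mathcal X$, let $H(x)\subseteq Q$ be spanned by the entries of the admissible terms of degree at most $3d$ that are dominated by $x$. This subspace is $M$-invariant. Choose $x$ with $\dim H(x)$ maximal. We claim that $H(x)=Q$.

Otherwise there is a non-zero linear form $f$ on $Q$ that vanishes on $H(x)$ and satisfies $f\circ M=\mu f$ for some $\mu\in\mathbb C$. View $f$ as a form on $U_{\mathbb C}$. Then $f(y_n)=\mu^nf(y_0)$. Every tail of $y$ spans $U$, so $\mu\ne0$ and $f(y_0)\ne0$. Normalise so that $f(y_0)=1$, and put $\omega=\mu/|\mu|$.

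Consider the following constraints on states $(u,v)\in U\times U_{\mathbb C}$, a real space of dimension at most $3d$:
$$\ell_i(u,u')\ge0,\qquad\ell_i(u,u')\pm\operatorname{Re}\ell_i(v,\omega v')\ge0,\qquad\ell_i(u,u')\pm\operatorname{Im}\ell_i(v,\omega v')\ge0$$
for all $i$, together with $\operatorname{Re}f(v)\ge0$. The sequence $(y_n,\omega^{-n}y_n)$ satisfies them, and its last slack is $|\mu|^n>0$. Proposition 8 gives a regular sequence $(\tilde x_n,v_n)$ of degree at most $3d$ that eventually satisfies them, with $\tilde x\in\mathcal X$ and with $f(v_n)\ne0$ for large $n$.

The sequence $w_n=\omega^nv_n$ then satisfies $|\ell_iw|\le2\ell_i\tilde x$ eventually. It is a sum of terms whose bases have distinct moduli. Hence each of these terms is admissible and dominated by $\tilde x$. One of them has an entry outside $\ker f$. Since $x+\tilde x$ dominates everything that $x$ or $\tilde x$ dominates, $H(x+\tilde x)\supsetneq H(x)$. This contradiction proves the claim.

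**Conclusion.** For each $\mu$, the admissible terms with base $\mu$ and degree at most $3d$ that are dominated by $x$ form a vector space closed under taking tails. Their entries lie in the generalised $\mu$-eigenspace of $M$ on $Q$. As $H(x)=Q$, their first entries fill this eigenspace.

If $p(n)\mu^n$ is admissible, then $p(0)$ lies in the same eigenspace. So one of these terms $q(n)\mu^n$ has $q(0)=p(0)$ in $Q$. Both terms are orbits of $M$ in $Q$, so $q(n)-p(n)\in R_{\mathbb C}$ for all $n$. ∎

### 3.4 Witnesses with Small Bases

Let $\Lambda(X)$ be the matrix that maps the coefficients of a polynomial vector $p$ of degree at most $3d$ to those of $\partial_1^Xp,\dots,\partial_m^Xp$. It has $d(3d+1)$ columns, and its entries are integer polynomials of degree at most one.

Call a complex number *critical* if it is a root of a non-zero minor of $\Lambda(X)$. Let $\Gamma$ consist of $0$ and the moduli of the critical numbers. By (F3), each component of $(0,\infty)\setminus\Gamma$ contains $m$ rationals whose size is polynomial in that of the loop. Fix such rationals. These and the positive critical numbers are the *candidates*. All candidates have polynomial size.

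**Proposition 10.** *A loop with a run over $\mathbb R$ (respectively $\mathbb Q$) has a real (respectively rational) witness of degree at most $3d$ whose bases are candidates and occur in its profile.*

*Proof.* Take $x$ from Proposition 8 in the real case, and from Proposition 9 in the rational case. We first modify its profile.

Each non-critical $\rho_i>0$ lies in an interval $[\gamma,\gamma')$, where $\gamma<\gamma'$ are consecutive in $\Gamma\cup\{\infty\}$. Replace it by a rational candidate in $(\gamma,\gamma')$, preserving all equalities and inequalities among the $\rho_i$. Keep the $k_i$.

System (2) prescribes the signs of certain entries of $\Lambda(\lambda)p$, and these prescriptions have not changed. By (F1), its solvability depends only on the supports and signs of the minimal dependences among the rows of $\Lambda(\lambda)$. By Cramer's rule these depend only on the signs of the minors. No base has moved onto or across a critical number, so every system (2) remains solvable. This proves the real case.

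In the rational case we choose the solutions as follows. For a base that was replaced, take a rational solution $p$ of (2). Then (W3) holds with $q=p$.

For a critical base $\lambda$, the term of $x$ solves (2) and has coefficients in $U$. By (F2), there is a solution $p$ with both properties over $\mathbb Q(\lambda)$. Since $U$ and the forms $\ell_i$ are rational, every conjugate term $\tau(p)(n)\tau(\lambda)^n$ is admissible. Proposition 9 gives a polynomial $q$ as in (W3) that satisfies (1), with $\mu=\tau(\lambda)$, for the old profile.

Now $|\mu|\in\Gamma$. So the modification preserves the relations $\rho_i<|\mu|$ and $\rho_i>|\mu|$, and at most turns $\rho_i=|\mu|$ into $\rho_i>|\mu|$. Hence (1) also holds for the new profile. ∎

Propositions 7 and 10 prove Theorem 3.

### 3.5 The Upper Bounds

**Proposition 11.** *Over $\mathbb R$ and over $\mathbb Q$, non-termination is in NP, and it is in P in each fixed dimension.*

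*Proof.* Guess a profile with $k_i\le3d$, with algebraic $\rho_i\ge0$ of polynomial size, and with $\rho_i>0$ for $i\in S$. It determines $Z$ and $N_Z$. Over $\mathbb R$, we must check that (2) is solvable in degree at most $3d$ for each positive value $\lambda$ in the profile. This is a linear system over $\mathbb Q(\lambda)$.

Over $\mathbb Q$, we must also impose (W3). For given $p$ and $\tau$, the conditions on $q$ are linear equations over $\tau(\mathbb Q(\lambda))$. So we may assume that $q=\tau(q_\tau)$ with $q_\tau$ over $\mathbb Q(\lambda)$ and of degree at most $3d$. The conditions then read:

- $\partial_i^\lambda q_\tau=0$ if $\rho_i<|\tau(\lambda)|$;
- $\deg\partial_i^\lambda q_\tau\le k_i$ if $\rho_i=|\tau(\lambda)|$;
- the coefficients of $q_\tau-p$ satisfy the rational equations defining $N_Z$.

Together with (2), they form one linear system over $\mathbb Q(\lambda)$ in $p$ and the $q_\tau$. By (F3), it can be written down in polynomial time. Different bases give separate systems, so no compositum of number fields is needed.

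For each system, guess the submatrix of a basic solution. Compute the determinants in Cramer's rule as polynomials in $\lambda$, and check all constraints by (F3). Propositions 7 and 10 show that this procedure is correct.

Now fix $d$. There are polynomially many minors of $\Lambda(X)$, so the candidates can be listed in polynomial time. Each linear system has boundedly many unknowns, so all submatrices can be tried.

It remains to enumerate profiles. For a witness $x$, the slack $\ell_ix$ is $o(n^k\rho^n)$ exactly when $\ell_i$ vanishes on a certain subspace of $\mathbb R^{2d}$. This subspace is spanned by the coefficient vectors in $(x_n,x_{n+1})$ of the monomials that grow at least as fast as $n^k\rho^n$. The set of such indices $i$ therefore consists of all forms in the span of at most $2d$ of the given forms. As $(\rho,k)$ varies, these sets form a chain with at most $2d+1$ members. A profile is determined by this chain and by one pair $(\rho,k)$ for each step in it. So only polynomially many profiles need to be tried. ∎

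### 3.6 The Lower Bound

We use the Klee–Minty cube, all of whose vertices appear in a single planar projection [12]. Related hardness results for linear programs with one product or one parameter are in [6, 19].

**Proposition 12.** *Over $\mathbb R$ and over $\mathbb Q$, non-termination is NP-hard for loops with non-strict inequalities.*

*Proof.* Let $\varphi$ be a 3-CNF formula with $k$ variables. Put $\varepsilon=1/5$ and $v_0=0$. Define a polytope $P\subseteq[0,1]^k$ by
$$\varepsilon v_{j-1}\le v_j\le1-\varepsilon v_{j-1}\qquad(1\le j\le k)$$
and by one inequality per clause. That inequality says that the values of the literals of the clause sum to at least $1-\varepsilon$, where the literals of variable $j$ have values $v_j$ and $1-v_j$. Let
$$\delta(v)=\sum_{j=1}^k\varepsilon^{2(k-j)}(v_j-\varepsilon v_{j-1})(1-\varepsilon v_{j-1}-v_j).$$

On $P$ we have $\delta\ge0$, with equality exactly when each $v_j$ is at an end of its range. There are $2^k$ such choices of ends. Each gives a rational point with all $v_j\in[0,\varepsilon]\cup[1-\varepsilon,1]$, and these points round to all the truth assignments. Since $3\varepsilon<1-\varepsilon$, the formula $\varphi$ is satisfiable if and only if $\delta$ has a zero on $P$.

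With $h(s)=s(1-s)$, the $j$-th product in $\delta$ equals $h(v_j)-\varepsilon^2h(v_{j-1})-\varepsilon(1-\varepsilon)v_{j-1}$. So the sum telescopes to
$$\delta(v)=v_k-v_k^2-L(v)$$
for a linear form $L$ of polynomial size. Consider the loop on $(t,u)\in\mathbb R\times\mathbb R^k$ given by the linear constraints
$$t\ge1,\qquad u\in tP,\qquad t'=t+u_k,\qquad u_k'\ge2u_k-L(u).$$

If $v\in P$ and $\delta(v)=0$, then $(1+v_k)^n(1,v)$ is a rational run. Conversely, in any real run the points $v=u/t$ and $v'=u'/t'$ lie in $P$ and satisfy
$$(1+v_k)v_k'\ge2v_k-L(v)=(1+v_k)v_k+\delta(v).$$
Hence $v_k'\ge v_k+\delta(v)/2$. As $v_k$ stays in $[0,1]$, the values of $\delta$ tend to $0$ along the run. By compactness, $\delta$ has a zero on $P$. ∎

Propositions 11 and 12 prove Theorem 1.

## 4 Loops over the Integers

### 4.1 Termination with a Precondition

*Proof of Theorem 5(i).* Consider the loop
$$0\le e'\le e\le1,\qquad u'=u-e,\qquad v'=v-u-u',\qquad r'=r-v,\qquad u,v,r\ge0.$$
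In an integer run, $r\ge0$ forces $v$ to be eventually zero, and then $u$ is eventually zero too. So $e=1$ during exactly the first $u_0$ steps, and
$$v_0=\sum_{j=1}^{u_0}(2j-1)=u_0^2.$$
Conversely, if $u_0\in\mathbb N$ and $v_0=u_0^2$, there is an integer run with $e_0=\min(1,u_0)$ and $r_0$ large enough.

By the unsolvability of Hilbert's tenth problem [18] and the identity $2ab=(a+b)^2-a^2-b^2$, it is undecidable whether a system of linear equations and equations $v=u^2$ has a solution in $\mathbb N$. Given such a system, take one copy of the above loop for each squaring equation, and one constant non-negative variable for each unknown. Let the initial polyhedron impose the linear equations and identify the initial values of $u$ and $v$ in each copy with the appropriate unknowns. A run from this polyhedron exists exactly when the system is solvable. ∎

### 4.2 Termination without a Precondition

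Under (D), a loop can force itself to read every finite word. This lets us encode a universality problem for automata with a bounded counter. The automaton below adapts the error-detection technique used for energy games and one-counter nets in [1, 9]. Encodings of Collatz-type maps and of finite control in integer loops appear in [4, 8].

*Proof of Theorem 5(ii).* Let $\mathcal M$ be a deterministic counter machine started with zero counters. Whether it halts is undecidable [21]. After adding a counter that is incremented after every instruction, we may assume that the sum of the counters is unbounded if $\mathcal M$ does not halt.

**Correct words.** Label the edges of the control graph by letters $\mathrm{inc}_j$, $\mathrm{dec}_j$ and $\mathrm{zero}_j$. Let $\mathcal P$ be the prefix-closed regular language of labels of paths from the initial location, followed by any sequence of decrement letters. A word is *correct* if it lies in $\mathcal P$ and can be executed from zero counters. Here $\mathrm{dec}_j$ requires counter $j$ to be positive, and $\mathrm{zero}_j$ requires it to be zero.

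If $\mathcal M$ halts, all correct words have length at most some $T$. Otherwise, for each $p$, some correct word $w_p$ raises the sum of the counters above $p$ and then returns it to zero.

**A weighted automaton.** We define a non-deterministic finite automaton $\mathcal A$ over these letters and a separator $\#$. Weights not specified below are zero. There is an *idle* state that loops on all letters except $\#$. The letter $\#$ can be read only in the idle state or in mode Sum, and it starts any one of the following modes.

- **Sum.** Increments weigh $+1$ and decrements weigh $-1$.
- **Syntax.** Follow a deterministic automaton for $\mathcal P$, and become idle on the first letter that leaves $\mathcal P$.
- **Dec$_j$.** The letter $\mathrm{inc}_j$ weighs $-1$ and $\mathrm{dec}_j$ weighs $+1$. Alternatively, on $\mathrm{dec}_j$, become idle with weight $0$.
- **Zero$_j$.** The letter $\mathrm{inc}_j$ weighs $+1$ and $\mathrm{dec}_j$ weighs $-1$. Alternatively, on $\mathrm{zero}_j$, become idle with weight $-1$.

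A path is *$p$-safe* if each of its finite segments has weight at least $-p$.

Suppose that $\mathcal M$ halts. Then every infinite word has a $(2T+2)$-safe path. Start idle, and consider each block that follows a $\#$. If the block is correct, use Sum. Otherwise use the mode that matches its first error, and become idle there. Each block then has non-negative total weight and at most $T+1$ non-zero weights, each equal to $\pm1$.

Suppose that $\mathcal M$ does not halt. Then $(\#w_p)^{p+1}\#$ has no $p$-safe path from any state. On a block $w_p$, mode Sum is not $p$-safe, and mode Syntax cannot read the next $\#$. Every other mode that can read the next $\#$ has total weight at most $-1$, and there are $p+1$ blocks.

**Reading bits.** Fix a surjection from $\{0,1\}^h$ onto the alphabet. Let $\mathcal B$ be the automaton on bits that simulates $\mathcal A$ by reading $h$ bits per letter.

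If $\mathcal M$ halts, every infinite binary word has a $(2T+2)$-safe path in $\mathcal B$. Otherwise, for each $p$, some finite binary word has no $p$-safe path from any state. To obtain it, concatenate $h$ encodings of $(\#w_p)^{p+1}\#$, separated by single bits. One of the copies is aligned with the letters read by $\mathcal B$.

**The loop.** Use variables $x,c,p$ and one variable $e_\theta$ for each transition $\theta$ of $\mathcal B$, subject to
$$e_\theta\ge0,\qquad\sum_\theta e_\theta=1,\qquad\sum_{\theta\text{ enters }s}e_\theta=\sum_{\theta\text{ leaves }s}e'_\theta\quad\text{for each state }s,$$
$$x\ge1,\qquad2x'=3x+\sum_\theta\operatorname{bit}(\theta)e_\theta,$$
$$p'=p,\qquad0\le c\le p,\qquad c'\le c+\sum_\theta\operatorname{weight}(\theta)e_\theta.$$

Over $\mathbb Z$, the first line describes a path of $\mathcal B$. The second says that $x'=\lceil3x/2\rceil$ and that the path reads the parities of this orbit. The third can be satisfied exactly when the path is $p$-safe; for a safe path take $c_0=p$ and $c_{n+1}=\min(p,c_n+\text{weight})$. Hence the loop has an integer run if $\mathcal M$ halts.

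The first $k$ parities of an orbit correspond bijectively to its starting value modulo $2^k$. Indeed, two starting values whose difference is $2^j$ times an odd number first differ in parity at step $j$. So (D) implies that the parity sequence of every orbit contains every finite binary word. If $\mathcal M$ does not halt, no such sequence has a $p$-safe path for any $p$, and the loop terminates over $\mathbb Z$. ∎
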